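\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\prf}{{\em Proof}. }
\newcommand{\qed}{\hspace*{\fill}$\Box$\medskip}
\newcommand{\cA}{{\cal A}}\newcommand{\cC}{{\cal C}}\newcommand{\cE}{{\cal E}}
\newcommand{\cF}{{\cal F}}\newcommand{\cG}{{\cal G}}\newcommand{\cH}{{\cal H}}
\newcommand{\cK}{{\cal K}}\newcommand{\cL}{{\cal L}}\newcommand{\cO}{{\cal O}}
\newcommand{\cP}{{\cal P}}\newcommand{\cQ}{{\cal Q}}\newcommand{\cR}{{\cal R}}
\newcommand{\cT}{{\cal T}}\newcommand{\cX}{{\cal X}}\newcommand{\cY}{{\cal Y}}
\newcommand{\cZ}{{\cal Z}}
\newcommand{\IZ}{{\mathbb Z}}\newcommand{\IQ}{{\mathbb Q}}\newcommand{\IR}{{\mathbb R}}
\newcommand{\IC}{{\mathbb C}}\newcommand{\ID}{{\mathbb D}}
\newcommand{\Def}{{\rm Def}}\newcommand{\Spec}{{\rm Spec}\,}
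\newcommand{\Hom}{{\rm Hom}}\newcommand{\Ext}{{\rm Ext}}\newcommand{\Fr}{{\rm Fr}}
\newcommand{\sHom}{{\cal H}om}\newcommand{\sEnd}{{\cal E}nd}
\newcommand{\fe}{{\mathfrak e}}

\begin{document}
\centerline{\Large\bf Derived equivalences across the walls of the K\"ahler cone}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Birational compact hyperk\"ahler manifolds are the special fibres of two
families which are isomorphic over a punctured disk. We prove that every
isomorphism of such families extends over the origin as a Fourier--Mukai
equivalence. The manifolds need not be projective, their deformation type is
arbitrary, and the limit may act on cohomology by a reflection. We also show
that the equivalences attached to the walls through a face of the K\"ahler cone
can be chosen to satisfy the braid relations.
\end{abstract}

\section{Introduction}

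Let $C$ be a smooth rational curve on a K3 surface $X$. Flopping $C$ in a general
one-parameter deformation of $X$ gives a second family with the same fibres. The
graphs of the isomorphisms between the general fibres converge to
$\Delta+C\times C$. This cycle comes from a derived equivalence, the spherical
twist in $\cO_C(-1)$, and the twists in the curves of an ADE configuration obey the
braid relations \cite{ST}. In higher dimensions Huybrechts proved
\cite[Thm.\ 2.5]{H}:

\bigskip
{\it --- Two birational compact hyperk\"ahler manifolds are the special fibres of
smooth proper families over a disk which are isomorphic away from the origin.}
\bigskip

The limit $\Gamma$ of the graphs identifies the two cohomology rings. Our main
result lifts $\Gamma$ to the derived category. It applies to all such pairs of
families, including those for which the action of $\Gamma$ on $H^2$ is not that of a
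birational map (Thm.\ \ref{limit}):

\bigskip
{\it --- Let $\cX,\cX'$ be smooth proper families of compact hyperk\"ahler manifolds over
a disk, and let $f$ be an isomorphism between them over the punctured disk.
Then, near the origin, the structure sheaf of the graph of $f$ extends to a perfect
complex on the fibre product which defines an equivalence
$D^b(\cX_0)\cong D^b(\cX'_0)$.}
\bigskip

It has the following consequence (Cor.\ \ref{transport}):

\bigskip
{\it --- Every parallel transport operator $H^2(X,\IZ)\to H^2(X',\IZ)$ which respects the
Hodge structures is induced by a Fourier--Mukai equivalence. In particular,
this holds for reflections in prime exceptional divisors, and for birational
maps between compact hyperk\"ahler manifolds, projective or not.}
\bigskip

The braid relations generalize as well. A birational contraction $X\to Y$ determines
a face of the K\"ahler cone. The walls through this face bound finitely many chambers
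$A$, each of which is the K\"ahler cone of a marked manifold $X_A$. We prove
(Thm.\ \ref{braid}):

\bigskip
{\it --- There are equivalences $\Phi_{AB}:D^b(X_A)\cong D^b(X_B)$, whose kernels are
Cohen--Macaulay sheaves and flat limits of graphs, such that
$\Phi_{BC}\circ\Phi_{AB}\cong\Phi_{AC}$ whenever no wall separates $B$ from both $A$ and $C$.
They extend over the whole Kuranishi space of $X$.}
\bigskip

Derived equivalence of birational projective hyperk\"ahler manifolds is a case of
the conjecture of Bondal--Orlov and Kawamata. It was proved for Mukai flops
\cite{Kaw,N2}, for moduli spaces on K3 surfaces \cite{HL}, and for the deformation types
K3$^{[n]}$ \cite{MSYZ}, OG10 \cite{HS} and Kum$_n$ \cite{DWZ}. The work closest to ours is that
of Kaledin \cite{K2}, who showed that two symplectic resolutions of a variety are
derived equivalent \'etale locally on the base. For the Springer resolution,
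Bezrukavnikov and Riche \cite{BR} constructed kernels which are limits of graphs and
satisfy braid relations. For symplectic resolutions of affine varieties such relations
are part of a conjecture of Bezrukavnikov and Okounkov, cf.\ \cite{ABM}.

Two ideas are taken from \cite{K2}: tilting bundles come from quantization in
characteristic $p$, and the twistor deformation bounds the number of bad
parameters. The use of a parameter deep inside a chamber to obtain relations
follows the theory of wall-crossing functors \cite{BLo}. To these we add three things.
The isomorphism classes of the bundles form a sheaf which can be glued and carried to
non-projective manifolds (Sect.\ \ref{rigid} and \ref{tilting}). The equation of
an exceptional divisor can be quantized, which deals with reflections
(Lemma \ref{agree}). Duality between the two sides of a wall gives the required
vanishing (Prop.\ \ref{vanish}).

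The braid relations are obtained for one contraction at a time. We do not prove
that a single choice of kernels works for all faces at once.

\bigskip\noindent
{\bf Notations.} Compact hyperk\"ahler manifolds are irreducible and of dimension $2n$.
We write $q$ for the Beauville--Bogomolov form and $\cK_X\subset\cC_X$ for the K\"ahler and
the positive cone. ``Birational'' stands for ``bimeromorphic''. $D^b(X)$ is the derived
category of complexes with bounded coherent cohomology, and $\circ$ denotes convolution
of kernels. Kuranishi spaces are germs.

\section{Walls of the K\"ahler cone}\label{walls}

We recall three facts about a compact hyperk\"ahler manifold $X$.

(1) The K\"ahler cone is a connected component of the complement in $\cC_X$ of the
{\it walls} $z^\perp$, where $z$ runs through the MBM classes of type $(1,1)$. These are
integral classes of negative square. They remain MBM in any deformation in which
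they remain of type $(1,1)$ \cite[Thm.\ 1.17, 1.19]{AV1}, and they include the
prime divisors of negative square. The components are called {\it chambers}. The walls
are locally finite in $\cC_X$. For $b_2\geq5$ this follows from \cite{AV2}. For $b_2\leq4$ either
the Picard number is at most one, or $X$ is projective and \cite[Prop.\ 17]{HT1} and
\cite[Sect.\ 6]{M1} apply.

(2) Every $\alpha\in\overline\cK_X\cap\cC_X$ is the pull-back of a K\"ahler class under a birational
morphism $\pi:X\to Y$ onto a normal K\"ahler space. This is a case of the transcendental
base point free theorem \cite{HX}. We call $\pi$ a {\it contraction}.

(3) Let $\pi$ be a contraction. The orthogonal complement $N$ of $\pi^*H^2(Y,\IQ)$ is negative
definite and of type $(1,1)$. The map $\pi$ deforms to $\cX\to\cY$ over $S:=\Def(X)$, and
$S\to\Def(Y)$ is a finite map of smooth germs of the same dimension. It identifies the
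locus $S_N$ on which $N$ stays of type $(1,1)$ with the space of locally trivial
deformations of $Y$, and these include projective ones arbitrarily close to $Y$
(\cite{N1}, \cite[Sect.\ 4]{BL}). The space $Y$ has rational Gorenstein singularities and is
stratified by finitely many symplectic leaves. Over a stratum of codimension $2m$ the
fibres of $\pi$ have dimension at most $m$ \cite[Thm.\ 2.3, Lemma 2.11]{K1}.

\medskip

Fix $\alpha$ and its contraction $\pi$. Let $S^\circ\subset S$ be the set over which $\cX\to\cY$ is an
isomorphism. A contracted curve in $\cX_t$ has its class in $N$. So $S^\circ$ contains all $t$ for
which no non-zero class of $N$ is of type $(1,1)$, and its complement is a proper analytic
subset. A {\it model} is a smooth proper family $\cX'\to S$ of compact hyperk\"ahler manifolds
with a fibrewise birational $S$-morphism to $\cY$. All models agree over $S^\circ$ and outside
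codimension two. This identifies their cohomology. Let $\Sigma$ be the finite set of
chambers whose closure contains $\alpha$.

\begin{proposition}\label{models}---
Every $A\in\Sigma$ is the K\"ahler cone of the special fibre $X_A$ of a unique model $\cX_A$.
If $A,B\in\Sigma$ are adjacent along $w=z^\perp$, then $z\in N$, and there are morphisms
$\cX_A\to\cY_w\leftarrow\cX_B$ over $\cY$ deforming the contractions of the curves with class in $\IQ z$.
One of the following holds for the special fibre $Y_w$.

i) (Flop) Both contractions are small and $Y_w$ is smooth outside codimension four.
The identification of $H^2$ is induced by the birational map.

ii) (Reflection) $X_A=X_B$ over $Y_w$, with irreducible exceptional divisor $D$. Outside
codimension four the singularities of $Y_w$ are transversally $A_1$ or $A_2$. If $F$ is the fibre
over such a singular point, the identification of Picard groups is
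$$\theta(L)=L\otimes\cO((L.F)D).$$
The same formula describes the strict transform from $\cX_A$ to $\cX_B$ of germs of line
bundles along $F$.
\end{proposition}

\prf Write a K\"ahler class of a model as the sum of a class from $Y$ and a class
$\lambda\in N_\IR$, which we may take to be rational. As $R^2\pi_*\cO=0$, a multiple of $\lambda$ is locally
over $\cY$ the class of a relatively ample line bundle. Two models with the same K\"ahler
cone are therefore locally the Proj of the same algebra. This proves uniqueness.

Suppose that $\cX_A$ has been found. Contract a very general class $\alpha_w$ of the common
facet of $A$ and $B$. The space called $N$ in (3) is $\IQ z$ for this contraction $X_A\to Y_w$.
Since $q(\alpha,z)=0$, the map to $\cY$ factors through its deformation $\cY_w$, and $z\in N$.

Assume that no divisor is contracted. Then $w$ is not orthogonal to a prime divisor, so
$B$ is positive on all prime divisors. By \cite[Prop.\ 4.2]{H}, $B$ is the K\"ahler cone of a
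birational manifold $X_B$. The class $\alpha_w$ is nef on both sides, so by the negativity lemma
its two pull-backs to a common resolution agree. Hence its contraction on $X_B$ also has
target $Y_w$. There is no stratum of codimension two, for it would produce an exceptional
divisor. A first order deformation of $X_A$ or $X_B$ is determined by its restriction to
the smooth locus of $Y_w$. So both maps $\Def(X_A)\to\Def(Y_w)\leftarrow\Def(X_B)$ are isomorphisms
by (3), which gives $\cX_B$.

Otherwise there is exactly one exceptional divisor $D$, because such divisors have
independent classes in $\IQ z$. The monodromy is then transitive on the components of the
Du Val fibre $F$, which leaves the types $A_1$ and $A_2$. The map $\Def(X_A)\to\Def(Y_w)$ sends the
hypersurface on which $z$ is of type $(1,1)$ isomorphically onto a smooth hypersurface, of
which it is the full preimage. So it is a cyclic cover. Markman's results \cite{M2},
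\cite[Sect.\ 3]{M3}, applied at a nearby projective point of the hypersurface, show that the
degree is two and that the involution $\iota$ acts on $H^2$ by $\theta$. Put $\cX_B=\iota^*\cX_A$.

The germs of line bundles along $F$ form the weight lattice. Strict transform is an
automorphism of this lattice which sends $D$ to $-D$. For $A_1$ this determines it. For $A_2$ it
commutes with the monodromy, so it is $\theta$ or $-1$. It does not change a bundle away from $D$,
so it is the identity modulo the root lattice. This excludes $-1$.\qed

Put $\Lambda=N\cap H^2(X,\IZ)$ and view it as a group of line bundles on each $X_A$. The set
$\Sigma$ is the set of chambers of a finite arrangement of rational hyperplanes in $N_\IR$. The
elements of $\Lambda$ in the chamber $A$ are ample for $X_A\to Y$.

\section{Rigid bundles}\label{rigid}

Let $\pi:X\to Y$ be a projective morphism of noetherian schemes with $R\pi_*\cO=\cO$. A sheaf
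is {\it acyclic} (over $Y$) if its higher direct images vanish. A vector bundle $E$ is
{\it rigid} if $\sEnd(E)$ is acyclic. It {\it generates} if $R\Hom(E,G)\ne0$ for all
$0\ne G\in D^-_{\rm coh}$ over every local ring of $Y$. It is {\it tilting} if it is rigid and generates.

A tilting bundle generates the category of perfect complexes. So the property is open on
$Y$, is stable under flat base change, and can be tested after a faithfully flat one. We
shall also use:
\begin{equation}\label{add}
\mbox{if $E$ is tilting and $E\oplus E'$ is rigid, then $E'$ is locally a summand of some $E^{\oplus a}$.}
\end{equation}
Indeed, $\Hom(E,E')$ has finite projective dimension over $\fe={\rm End}(E)$ and no higher $\Ext$
into $\fe$. Hence it is projective.

A {\it system} consists of an Azumaya algebra $\cA$ on $X$ and finitely many right $\cA$-modules
$P_\mu$, locally free of rank one. It is {\it rigid} if $\cA$ and all $\sEnd_\cA(P_\mu)$ are acyclic.
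A splitting $\cA=\sEnd(E_0)$ gives vector bundles $E_\mu=P_\mu\otimes_\cA E_0$. Systems are torsors under a
group $({\rm GL}_r\times\dots\times{\rm GL}_r)/{\mathbb G}_m$, and a rigid system has acyclic adjoint bundle.
We denote by $\cR_Y$ the \'etale sheaf on $Y$ associated with the presheaf of isomorphism
classes of rigid systems, or of rigid bundles, according to context.

\begin{lemma}\label{base}---
i) Let $Y$ be the spectrum of an excellent henselian local ring, and let $X_0\subset X$ be cut out
by a sequence $t$ in the maximal ideal which is regular on $X$. Then restriction to $X_0$ is
bijective on isomorphism classes of rigid bundles and of rigid systems. A bundle is
acyclic, or tilting, if its restriction is.

ii) Let $Y$ be a variety over an algebraically closed field and let $g:V\to Y$ be a regular
morphism of noetherian schemes. Then $g^{-1}\cR_Y=\cR_V$. If $g$ is surjective with
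geometrically connected fibres, then $\cR_Y(Y)=\cR_V(V)$.
\end{lemma}

\prf i) The last assertion follows from Nakayama's lemma. Since $H^1$ and $H^2$ of the
adjoint bundle vanish, objects and isomorphisms lift to all orders in $t$. They
algebraize over the $t$-adic completion by Grothendieck's existence theorem. Then apply
Artin--Popescu approximation.

ii) If $g$ is smooth, the henselian local ring of $V$ at a closed point arises from that of
$Y$ by adjoining variables $t$. So the stalks agree by i). In general $V$ is locally a limit
of smooth $Y$-schemes, by Popescu's theorem. Objects and isomorphisms over a strict
henselization of $V$ come from a finite stage. A rigid object is already rigid there,
by base change for the highest non-zero cohomology group. So the stalks agree again.
The last statement holds for any \'etale sheaf \cite[Tag 0A3H]{St}.\qed

By GAGA, i) also applies to germs of analytic bundles along a fibre.

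From now on a {\it wall} $X_+\stackrel{\pi_+}{\to}Z\stackrel{\pi_-}{\leftarrow}X_-$ is a diagram $X_A\to Y_w\leftarrow X_B$ as in
Prop.\ \ref{models}, or one obtained from it by smooth base change, localization, or
reduction modulo a large prime. Let $j:U\to Z$ be the smooth locus, and let $Z^\circ$ be the
complement of the strata of codimension $\geq4$. If a bundle $\cF$ on $X_\pm$ and its dual are
acyclic over $Z$, then by duality
\begin{equation}\label{cm}
\pi_{\pm*}\cF\mbox{ is maximal Cohen--Macaulay, and so equals }j_*(\cF|_U).
\end{equation}
Let $F=\bigcup F_i$ be the fibre over a point of $Z^\circ\setminus U$. We write $\cO(\omega_i)$ for the germ of line
bundle along $F$ which has degree one on $F_i$ and degree zero on the other component, if any.

\begin{lemma}\label{duval}---
Let $E$ be a germ of a rigid bundle along $F$ with the same slope $\delta$ on all $F_i$, and assume
$|\delta|<1/2$. Then $E\cong\cO^a\oplus\bigoplus_i\cO(\pm\omega_i)^b$, where $b=|\delta|\,{\rm rk}E$ and the sign is that of $\delta$.
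\end{lemma}

\prf Say $\delta\geq0$. Bundles on a chain of projective lines are sums of line bundles. As the
fibres have dimension one, $H^1(\sEnd E)$ vanishes on $F$ and on each $F_i$. So all degrees
of the summands of $E|_F$ are $0$ or $1$. There is a trivial summand because $\delta<1/2$. This
rules out the bidegree $(1,1)$, since $H^1(F,\cO(-1,-1))\ne0$. Thus the assertion holds on $F$.
The ideal $I$ of $F$ is globally generated. Hence $H^1(F,\sEnd E\otimes I^c/I^{c+1})=0$ for all $c$, and
the isomorphism lifts.\qed

Two bundles $E^\pm$ on $X_\pm$, rigid over $Z$, are {\it matched} if $E^+|_U\cong E^-|_U$ and if, in the
case of a reflection, they have slopes $\pm\delta$ on the $F_i$ with $|\delta|<1/2$.

\begin{lemma}\label{match}---
Let $\cX_\pm\to\cZ$ be projective over a local ring as in Lemma \ref{base} i), and let $t$ be a
sequence, regular on $\cX_\pm$ and $\cZ$, which cuts out a wall. In the case of a reflection assume
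that the lifts of germs $L$ and $\theta(L)$ along $F$ to $\cX_+$ and $\cX_-$ are isomorphic on the
infinitesimal neighbourhoods of $U$. Let $\cE^\pm$ be bundles on $\cX_\pm$ whose restrictions $E^\pm$ are
matched and satisfy $H^1(X_+,\sEnd E^+)=0$. Then $\cE^+$ and $\cE^-$ have isomorphic direct images
on $\cZ$. The same holds for analytic germs.
\end{lemma}

\prf Put $\fe=\pi_{+*}\sEnd E^+$. By (\ref{cm}) it has depth $\geq4$ along $Z\setminus Z^\circ$, so
$H^1(Z^\circ,\fe)=H^1(Z,\fe)=0$. Let $E^\pm_a$ be the reduction of $\cE^\pm$ modulo $(t)^a$, and suppose
that an isomorphism $\varphi:E_a^+|_U\cong E_a^-|_U$ is given.

We claim that $\varphi$ lifts to order $a+1$ locally on $Z^\circ$. This is clear on $U$. At the other
points Lemma \ref{duval} shows that $E^-$ arises from $E^+$ by applying $\theta$ to each summand. So
there is an isomorphism over $U$ to order $a+1$. It differs from $\varphi$ by an automorphism of
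$E_a^+|_U$. This automorphism extends to $E^+_a$ by (\ref{cm}) and lifts by rigidity, which proves
the claim. The local lifts form a torsor under a sum of copies of $\fe$, so $\varphi$ lifts globally.

Next, $\pi_{\pm*}E_a^\pm=j_*(E_a^\pm|_U)$. Over $Z^\circ$ this follows from Lemma \ref{duval} and (\ref{cm}), and
the preimage of $Z\setminus Z^\circ$ has codimension $\geq2$. By the theorem on formal functions the two
direct images have isomorphic $t$-adic completions. Approximating the isomorphism and its
inverse modulo $t$ gives the assertion.\qed

\section{Quantization}\label{quant}

In this section $V=\Spec R$ is a normal affine complex variety and $\pi:X\to V$ is a
projective resolution with an exact symplectic form $d\eta$. We spread out over a finitely
generated ring and pass to a fibre over $k=\overline{\mathbb F}_p$, keeping the notation. ``For
$p\gg0$'' means for all such fibres over a dense open subset of the base. Any finite number
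of statements about coherent cohomology then carry over from $\IC$, for instance
$R\pi_*\cO=\cO$. A {\it constant} depends only on the complex data.

We use the following results of Bezrukavnikov and Kaledin \cite{BK}, as stated in
\cite[Sect.\ 1.1--1.4]{BV}. A Frobenius-constant quantization is a sheaf $\cO_h$ of complete flat
$k[[h]]$-algebras deforming $\cO_X$ in the direction of the Poisson bracket, together with a
suitable identification of its centre with $\cO_X^p[[h]]$. It is locally free of rank $r^2=p^{\dim X}$
over its centre, and $\cO_h[1/h]$ is Azumaya. The quantizations compatible with $\eta$ have an
invariant $\rho\in H^1_{et}(X,\cO^*/\cO^{*p})$, which commutes with restriction to open sets. The map
$\rho$ is injective if $H^1(X,\cO/\cO^p)=0$ and surjective if $H^2(X,\cO/\cO^p)=0$. Here both groups
vanish, and we take $\rho=0$. This quantization has an $\cO^p_X$-linear anti-automorphism with
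$h\mapsto-h$. (We do not need the formula for the Brauer class in \cite{BK}, which is corrected
in \cite{BV}.)

Identify $\cO^p_X$ with $\cO_X$, so that $\cO_h/h=\Fr_*\cO_X$. As $H^1(\cO)=H^2(\cO)=0$, each line bundle $L$
lifts to a locally free right $\cO_h$-module $P_L$, unique up to isomorphism. The sheaf
$$\cH(L,L')=\sHom_{\cO_h}(P_L,P_{L'})$$
is a flat deformation of $\Fr_*(L^{-1}\otimes L')$. By Grothendieck's existence theorem all these
sheaves are vector bundles on $X\otimes_RR[[h]]$. If $L^{-1}\otimes L'$ is acyclic, over $V$ or over an
intermediate contraction, then so is $\cH(L,L')$.

Thus $\cO_h$ and finitely many $P_L$ give a rigid system over $R((h))$. The map $R\to R((h))$ is
regular and faithfully flat. Its fibres are geometrically integral, because
$R'\otimes_RR((h))=R'((h))$ is a domain for every domain $R'$ finite over $R$. By Lemma \ref{base} the
system comes from a unique section $\tau\in\cR_V(V)$.

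\begin{lemma}\label{split}---
\'Etale locally on $V$ the system $\tau$ has a splitting with $\det E_0$ trivial. The resulting
bundle $E_L$ has rank $r$ and slope $(L.C)/p$ on every contracted curve $C$.
\end{lemma}

\prf The automorphism $h\mapsto-h$ of $R((h))$ turns $\cO_h[1/h]$ into its opposite. By Lemma
\ref{base}, the algebra $\cA$ of $\tau$ is locally isomorphic to $\cA^{op}$. Its Brauer class is thus locally
killed by $2$ and by the odd number $r$. So $\cA=\sEnd(E)$, and $E^\vee\cong E\otimes J$ for a line bundle $J$.
Take $E_0=E\otimes\det E\otimes J^{(r+1)/2}$. The bundle $E_L\otimes E_0^\vee$ deforms $\Fr_*L$, and
$c_1(\Fr_*L)-c_1(\Fr_*\cO)=(r^2/p)\,c_1(L)$. This gives the slope.\qed

We call such a splitting {\it normalized}. By faithful flatness, $\sHom(E_L,E_{L'})$ is acyclic if
and only if $\cH(L,L')[1/h]$ is.

\begin{lemma}\label{gen}---
Let $L$ be ample. There is a constant $l$ such that, for $p\gg0$ and any line bundle $L_0$, the
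bundle $\bigoplus_{0\leq i<l}E_{L_0\otimes L^i}$ generates.
\end{lemma}

\prf Over $\IC$, resolve $R$ by finite free graded modules over $\bigoplus_{i\geq0}H^0(L^i)$. In the steps
$1,\dots,\dim X+1$ the generators have degrees in some interval $[1,l]$. This remains true for
$p\gg0$, and so does the acyclicity of all $L^i$ with $i\geq0$.

Write $P_i=P_{L_0\otimes L^i}$. The groups $\Hom(P_a,P_b)$ with $a\leq b$ form a flat deformation of the
section ring, viewed as a $\IZ$-algebra. For each $b$ the module $R$ deforms to ${\rm End}(P_b)$, so its
resolution deforms too. We obtain a complex ending in $P_b$ whose other terms are sums of
$P_{b-1},\dots,P_{b-l}$. It is exact except at the left end, since this holds modulo $h$. Its extension
class lies in a cohomology group of degree $>\dim X$ and so vanishes. Hence $P_b$ belongs to
the thick subcategory generated by $P_{b-l},\dots,P_{b-1}$. By induction the thick subcategory
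generated by $P_0,\dots,P_{l-1}$ contains $P_{pi}\cong P_0\otimes L^i$ for all $i\geq0$. These generate.\qed

Let $\xi$ be a point of $V$, and let $H$ be a finite module over the local ring of $R[[h]]$ at
$(\xi,h)$ with $H/hH$ of finite length. Put
$$e(H)={\rm length}(H/hH)-{\rm length}(\ker h).$$
This number is additive and depends only on $H[1/h]$. It is at least the length of $H$ at the
prime $\xi R[[h]]$. Note also that $\Fr_*$ multiplies lengths at $\xi$ by $p^{\dim\xi}$.

\begin{lemma}\label{count}---
Let $L$ be ample, let $d>0$, and let $\xi$ be the generic point of a stratum of codimension $2m>0$.
There is a constant $c$ with the following property. Given $M$, for $p\gg0$ the module
$H_j=H^m(X,\cH(L^{j+d},L^j))$ vanishes at $\xi R[[h]]$ for all but $c$ integers $j\in[-M,M]$.
\end{lemma}

\prf We assemble the $\cH(L^{j+d},L^j)$ into one deformation of a line bundle on the twistor
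family. Only the Poisson bracket and the centre of $\cO_h$ will matter. So we may replace $\cO_h$
by $\sEnd(P_{L^{-M}})$ and, changing $M$, consider the range $0\leq j<M$. Assume $p>M+d$.

First recall the twistor deformation $({\mathfrak X},\cL)$ of $(X,L)$ over $\IC[[t]]$. The
${\mathbb G}_m$-torsor of $\cL$ is symplectic with moment map $t$. The map from ${\mathfrak X}$ to its affinization
is projective, and it is one-to-one away from $t=0$ \cite[Lemma 2.2, 2.5]{K2}. So a power of $t$
kills the higher cohomology of $\cL^{-d}$. Hence there is a constant $c_0$, independent of $M$, such
that $t^{c_0}$ kills $H^m(\cL^{-d}/t^M)$.

A local generator $s$ of $\cL$ trivializes ${\mathfrak X}$, by the Hamiltonian flow of $\log s$. With a
suitable sign of $t$, replacing $s$ by $us$ changes the trivialization by the Poisson automorphism
$\varphi$ of $\cO_X[[t]]$ given by
\begin{equation}\label{flow}
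\varphi(f)\equiv f \bmod t,\qquad\partial_t\varphi(f)=u^{-1}\{u,\varphi(f)\}\qquad(f\in\cO_X).
\end{equation}
The pairs $(\varphi,u)$ modulo $t^M$ form a sheaf of groups $\overline\cG_M$, with product
$(\varphi\varphi',u\varphi(u'))$. It is defined whenever $M!$ is invertible, and it is a successive central
extension of $\cO^*$ by copies of $\cO$. As $H^1(\cO)=0$, all $\overline\cG_M$-cocycles lifting $L$ are cohomologous.
In characteristic $p\gg0$ any such cocycle therefore describes the reduction of
$({\mathfrak X},\cL)/t^M$.

Now let $\cQ_M=\cO_h[t]/\prod_{0\leq j<M}(t-jh)$. Evaluation at $t=jh$ embeds it in $\prod_{0\leq j<M}\cO_h$, with
equality after inverting $h$. Moreover $\cQ_M/h=\cO_X[t]/t^M$. A sequence $(b_j)$ lies in $\cQ_M$ if and only
if $((b_{j+1}-b_j)/h)$ lies in $\cQ_{M-1}$. Let $\cG_M$ be the sheaf of sequences $(g_0=1,g_1,\dots,g_M)$
of units of $\cO_h$ for which $u=(g_{j+1}g_j^{-1})_j$ lies in $\cQ_M$. For $b\in\cO_h$ the sequence
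$b_j=g_jbg_j^{-1}$ satisfies
$$(b_{j+1}-b_j)/h=h^{-1}[u_j,b_j]\,u_j^{-1}.$$
Since $\cQ_{M-1}/h$ is commutative, induction on $M$ shows that $(b_j)\in\cQ_M$. So conjugation by
$(g_j)$ is an automorphism of $\cQ_M$, and modulo $h$ it is the $\varphi$ of (\ref{flow}). It follows that
$\cG_M$ is a sheaf of groups mapping to $\overline\cG_M$.

The map $\cG_{M+1}\to\cG_M$ is surjective, and its kernel is given by $g_{M+1}\in1+h^M\cO_h$. As
$H^2(\cO)=0$, a cocycle for $L$ lifts step by step to $\cG_{M+d}$. Its $j$-th entry defines $P_{L^j}$.
The sheaf $\cH(L^{j+d},L^j)$ is glued by
$$b\mapsto g_jbg_{j+d}^{-1}=(g_jbg_j^{-1})(u_{j+d-1}\cdots u_j)^{-1}.$$
These maps preserve $\cQ_M$. They define a coherent subsheaf $\cH\subset\bigoplus_{0\leq j<M}\cH(L^{j+d},L^j)$,
with equality after inverting $h$, such that $\cH/h\cong\cL^{-d}/t^M$.

Localize at $(\xi,h)$, where $H^m$ is right exact. The length $c_1$ of $H^m(L^{-d})$ at $\xi$ is finite,
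since the fibres over the proper generizations of $\xi$ have dimension $<m$. It is a constant. Then
$$\sum_j e(H_j)=e(H^m(\cH))\leq{\rm length}\,H^m(\cH/h)\leq c_0c_1p^{\dim\xi}.$$
On the other hand, $e(H_j)$ is the length of $\overline H_j/h$, where $\overline H_j$ is $H_j$ modulo $h$-torsion.
This is a module over ${\rm End}(P_{L^j})/h=R$, on which the centre acts through Frobenius. So
$e(H_j)$ is a multiple of $p^{\dim\xi}$. Take $c=c_0c_1$.\qed

For the rest of the section let $X=X_+\to Z\leftarrow X_-$ be a wall over $V$. We quantize $X_-$ using
the same form $\eta$. For $L$ on $X_+$ let $L'$ be the corresponding bundle on $X_-$, that is, the
strict transform or $\theta(L)$. In the second case we consider only those $L$ which have the
same degree on all $F_i$.

\begin{lemma}\label{agree}---
For $p\gg0$ the two quantizations are isomorphic over $U\otimes_RR[[h]]$, and under this
isomorphism $P_L\cong P_{L'}$.
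\end{lemma}

\prf For a flop, $Z$ has depth $\geq4$ along $Z\setminus U$. So $H^1(U,\cO)=H^2(U,\cO)=0$ and
$H^1(U,\cO/\cO^p)=0$. Hence the quantizations and the modules agree on the formal scheme $U[[h]]$.
Their direct images on $Z$ then agree, and these algebraize.

For a reflection the quantizations are equal. By symmetry we may assume $d=L.F\geq0$.
The sheaf $\cH=\cH(L,L')$ deforms $\Fr_*\cO(dD)$, and we shall lift the canonical section $s$. Let
$\xi$ be a generic point of $Z\setminus U$ and let $H$ be the stalk of $R^1\pi_{+*}\cH$ at $(\xi,h)$. Filtering by the
order of the pole shows that $R^1\pi_{+*}\cO(dD)$ has length $\sum_{i=1}^d(2i-1)=d^2$ at $\xi$. So $H/hH$ has
length $d^2p^{\dim X-2}=(dr/p)^2$.

By Lemmas \ref{duval} and \ref{split}, $E_L$ has $dr/p$ summands of the form $\cO(\omega_i)$, and $E_{L'}$ has as
many of the form $\cO(-\omega_i)$. Each pair contributes to $R^1\pi_{+*}\sHom(E_L,E_{L'})$, because
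$H^1(F,\cO(-\omega_i-\omega_{i'}))\ne0$. Thus $e(H)\geq(dr/p)^2$, and $H$ has no $h$-torsion.

The obstruction to extending a partial lift of $s$ lies in $H^1(X,\cO(dD))$. This group injects
into $H^0(Z,R^1\pi_{+*}\cO(dD))$, as $\pi_{+*}\cO(dD)=\cO_Z$. We have just seen that the obstruction
vanishes at each $\xi$. So it is supported on a subset of $Z$ of codimension $\geq3$. The preimage
of this subset has codimension $\geq2$, and restriction to its complement is injective on $H^1$.
Hence the obstruction is zero, and $s$ lifts to a map $P_L\to P_{L'}$.

The determinant of this map is a section of some $\cO(d'D)$, since line bundles deform uniquely.
Modulo $h$ it generates $H^0(X,\cO(d'D))=R$. So it vanishes only along $D$.\qed

\begin{proposition}\label{vanish}---
Let $\Lambda$ be a finitely generated group of line bundles on $X_+$ with a surjection
$\ell:\Lambda\to\IZ$. Assume that $\mu$ is ample over $Z$ if $\ell(\mu)>0$, and comes from $Z$ if $\ell(\mu)=0$.
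There is a constant $c$ with the following property. Given $M$, for $p\gg0$ there is a set of at
most $c$ ``bad'' integers such that $\sHom(E_\mu,E_\nu)$ and $\sHom(E_{\mu'},E_{\nu'})$ are acyclic over $Z$
whenever $\ell(\mu)$ and $\ell(\nu)$ lie in a subinterval of $[-M,M]$ without bad integers.
\end{proposition}

\prf Cover $Z$ by finitely many affine open sets on which $\ker\ell$ becomes trivial. This
reduces us to the case $Z=V$ and $\Lambda=\{L^j\}$, with $L$ and $L'^{-1}$ ample. Let $l$ serve for both
in Lemma \ref{gen}. For $0<d\leq l$ put
$$\cF_+=\cH(L^{j+d},L^j)[1/h],\qquad\cF_-=\cH(L'^{j+d},L'^j)[1/h].$$
These agree over $U$ by Lemma \ref{agree}, and $\cF_+^\vee$ and $\cF_-$ are acyclic. Call $j$ bad if, for some
$d$ and some stratum of codimension $2m>0$, one of $R^m\pi_{+*}\cF_+$ and $R^m\pi_{-*}\cF_-^\vee$ is non-zero
at the generic point $\xi R((h))$ of the stratum. Lemma \ref{count} bounds the number of bad
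$j$. We claim that $\cF_+$ and $\cF_-^\vee$ are acyclic if $j$ is not bad.

The supports of their higher direct images are preimages of closed subsets of $V$, since the
bundles come from $\tau$. These subsets are unions of strata. Indeed, over $\IC$ the flows of
Hamiltonian vector fields trivialize $X_\pm\to V$ along a stratum. By Artin approximation
$X_\pm\to V$ is \'etale locally the product of a transversal slice and an affine space, the latter
corresponding to the stratum. Finitely many such charts cover the stratum, and they persist
for $p\gg0$. By Lemma \ref{base} ii) a rigid system comes locally from the slice.

If the claim fails, localize at a generic point of the union of the supports. It is the
generic point of a stratum, of codimension $2m$ say. As $j$ is not bad, the direct images of
$\cF_+$ and $\cF_-^\vee$ vanish in degrees $\geq m$. In particular $m\geq2$. The modules $\pi_{\pm*}\cF_\pm$ agree on
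the punctured spectrum by (\ref{cm}). The closed fibres have codimension $\geq2$, so these modules
are equal. Call them $G$.

By local duality $H^i_{\mathfrak m}(R\pi_{\pm*}\cF_\pm)$ is dual to $R^{2m-i}\pi_{\pm*}\cF_\pm^\vee$. For the sign $+$ it therefore
vanishes when $i<2m$. The higher direct images of $\cF_+$ have finite length, so we obtain injections
$$R^i\pi_{+*}\cF_+\hookrightarrow H^{i+1}_{\mathfrak m}(G)\qquad(0<i<m).$$
But $G=R\pi_{-*}\cF_-$. So the right hand side is dual to $R^{2m-i-1}\pi_{-*}\cF_-^\vee$, which is zero because
$2m-i-1\geq m$. Hence $\cF_+$ is acyclic at our point. By symmetry so is $\cF_-^\vee$. This contradiction
proves the claim.

In an interval without bad integers, any sum of at most $l+1$ consecutive bundles $E_{L^j}$ is
thus rigid, and any sum of $l$ consecutive ones is tilting. By (\ref{add}) and induction all of
them are locally summands of powers of one rigid bundle. The same holds on $X_-$.\qed

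\section{Tilting bundles}\label{tilting}

We return to the contraction $X\to Y$ of Sect.\ \ref{walls}. A {\it local bundle} on $X_A$ is a
collection of vector bundles on the preimages of the members of an open cover of $Y$, which
are isomorphic locally on $Y$ over the overlaps. No cocycle condition is imposed.

\begin{proposition}\label{exist}---
There are local bundles $T^C_A$ on $X_A$, for $A,C\in\Sigma$, whose germs over every point of $Y$ have
the following properties.

i) $T_A^C$ is tilting over $Y$.

ii) If $A,B$ are adjacent along $w$, and $C,C'$ lie on the same side of $w$, then
$T_A^C\oplus T_A^{C'}$ is rigid over $Y_w$.

iii) If $A,B$ are adjacent, then $T_A^C$ and $T_B^C$ are matched.
\end{proposition}

\prf In the first three steps we assume that $Y$ is projective.

{\it Step 1.} We construct a smooth surjection $V\to Y$ with geometrically connected fibres
such that $V$ is affine and $X\times_YV$ has an exact symplectic form. By Jouanolou's device there
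is a bundle $Y_1\to Y$ of even-dimensional affine spaces with $Y_1$ affine. The symplectic form of
$X$ is exact on the formal neighbourhood of each fibre \cite[Cor.\ 2.8]{K1}. So, formally along
each fibre of $X\times_YY_1\to Y_1$, there is a one-form with symplectic differential. Approximate it
by a global one-form modulo the square of the maximal ideal. We find one-forms
$\eta_1,\dots,\eta_b$ such that along every fibre some $d\eta_i$ is non-degenerate.

On $(X\times_YY_1)\times{\mathbb A}^{2b}$ put $\eta=\sum(x_i\eta_i+y_idx_i)$. Then $d\eta$ is non-degenerate exactly where
$\sum x_id\eta_i$ is non-degenerate on $X\times_YY_1$. Its Pfaffian is pulled back from a section of a line
bundle on $Y_1\times{\mathbb A}^{2b}$. Let $V$ be the non-vanishing locus of this section. It is affine, and its
fibres over $Y$ are non-empty open subsets of affine spaces. All $X_A$ are isomorphic in
codimension one, so $\eta$ serves for each $X_A\times_YV$.

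{\it Step 2.} We construct the bundles in characteristic $p$. Choose $\lambda_A\in\Lambda$ in each chamber
$A$, and let $l$ serve for all of them in Lemma \ref{gen}. Put
$$Q=\{i\lambda_A\mid0\leq i<l,\ A\in\Sigma\},\qquad I_C=a\lambda_C+Q.$$
Let $\ell_w:\Lambda\to\IZ$ be a primitive equation of the wall $w$. By the base point free theorem its
kernel comes from $Y_w$. There is a constant $b'$ such that, for large $a$ and $\mu\in I_C$, the integer
$\ell_w(\mu)$ has the sign of $\ell_w(\lambda_C)$ and absolute value in $[a/2,b'a]$. Let $c$ be the sum of the
constants of Prop.\ \ref{vanish} over all adjacent pairs. Fix $c+1$ large values of $a$ for which
these intervals are disjoint, then an $M$ exceeding all the intervals, and then $p\gg0$. For one of the values
$a$, no bad integer has absolute value in $[a/2,b'a]$. We use this $a$.

Sect.\ \ref{quant} gives systems on $X_A\times_YV$ indexed by $\bigcup I_C$. By Lemma \ref{base} ii) they descend
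to sections $\tau_A$ over $Y$. The proof of Lemma \ref{split} gives normalized splittings over every
strict henselization of $Y$. Put $T^C_A=\bigoplus_{\mu\in I_C}E_\mu$. Property ii) holds by Prop.\ \ref{vanish}.

The isomorphisms of Lemma \ref{agree} descend to the strict henselizations of $Y$. Indeed, by
Popescu's theorem they are defined over a smooth cover, and this has a section. For a
reflection we use the same splitting on both sides. For a flop we use on $X_B$ the reflexive
extension of $E_0|_U$. It is locally free, being a reflexive module of rank $r$ over an Azumaya
algebra of degree $r$ on a regular scheme. With these normalized splittings iii) holds. The
condition on slopes follows from Lemma \ref{split}, as $p$ is large.

For i), let $\mu,\nu\in I_C$. By ii), iii) and (\ref{cm}), the bundles $\sHom(E_\mu,E_\nu)$ on adjacent $X_A$ and
$X_B$ have the same derived direct image on $Y_w$. So their cohomology over $Y$ does not depend
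on $A$. Choose $A$ whose closure contains $\nu-\mu$. Then $\nu-\mu$ is acyclic on $X_A$, by
Kawamata--Viehweg vanishing for the fixed finite set $Q-Q$. Hence $\sHom(E_\mu,E_\nu)$ is acyclic.
Thus every $T_A^C$ is rigid, and it generates by Lemma \ref{gen}.

{\it Step 3.} We lift to $\IC$. We may assume that the ring of definition is smooth over $\IZ$.
Its chosen $k$-point lifts to an embedding into the Witt ring $W=W(k)$, by taking algebraically
independent lifts of \'etale coordinates. Its inclusion in $\IC$ then extends to $W$.

By Lemma \ref{base} i) the restriction of $\cR_{Y_W}$ to the closed fibre is $\cR_{Y_k}$. As $Y_W$ is proper,
$\tau_A$ extends to $Y_W$, by proper base change for sheaves of sets \cite[XII, 5.1]{SGA}. Over the
strict henselization at a closed point the extension is split by the lifts of the $E_\mu$, and the
splitting is normalized. Properties i) and ii) lift by Nakayama's lemma. Property iii) lifts by
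Lemma \ref{match}, whose hypothesis holds because $D$ lifts. The formula for the slopes persists,
as contracted curves specialize. All this spreads to \'etale neighbourhoods of the closed points,
and these cover $Y_W$.

Now pass to $\IC$. Two normalized splittings differ by a torsion line bundle, and in
characteristic zero such a bundle is locally trivial over $Y$ by the base point free theorem.
So the germs $T_A^C$ do not depend on the splittings. They form the required local bundles.

{\it Step 4.} Let $Y$ be arbitrary. Over $S_N$ the family $\cY$ is locally a product. The coordinate
vector fields of a product chart lift to each $\cX_A|_{S_N}$. This is clear over the strata of
codimension $\leq2$, and the preimage of the other strata has codimension $\geq2$. The lifts descend
to the $\cY_w|_{S_N}$. Their flows trivialize the whole diagram over the chart. By Lemma \ref{base} i),
the sheaf of germs of rigid bundles is constant along the slices $\{v\}\times S_N$ of any chart.

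Cover $Y$ by finitely many charts $V_i\times S_N$, and choose $V_i'\Subset V_i$ which still cover. Shrink
$S_N$ to a polydisk so small that a slice $\{v\}\times S_N$ with $v\in V'_i$ lies in the $j$-th chart as soon as it
meets $V_j'\times S_N$. Choose $s\in S_N$ with $\cY_s$ projective. The first three steps apply to the diagram
over $s$. Extend the resulting local bundles to each chart, constantly along the slices. On a
slice as above, the $i$-th and the $j$-th extension are sections of a constant sheaf which agree
over $s$. So they agree over $0$, and we get local bundles over $Y$. They satisfy i)--iii),
because these conditions are local on $Y$.\qed

\section{Limits of isomorphisms}

We now turn the local bundles into kernels. Kernels, unlike the bundles, glue.

\begin{proposition}\label{kernel}---
For $A,B,C\in\Sigma$ there is a coherent sheaf $\cP^C_{AB}$ on $\cX_A\times_S\cX_B$, flat over $S$, with
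Cohen--Macaulay special fibre, and equal to the structure sheaf of the graph over $S^\circ$. One has
$$\cP^C_{AA}=\cO_\Delta,\qquad\cP^C_{BB'}\circ\cP^C_{AB}\cong\cP^C_{AB'}.$$
If $A,B$ are adjacent along $w$, then $\cP^C_{AB}$ depends only on the side of $w$ on which $C$ lies.
\end{proposition}

\prf Fix $y\in Y$. By Lemma \ref{base} i), the germ $T^C_A$ extends uniquely to a tilting bundle
$\cT_A$ on $\cX_A$ over $(\cY,y)$. By Lemma \ref{match} and the last assertion of Prop.\ \ref{models}, the
$\cT_A$ are strict transforms of one another. So they have the same algebra of endomorphisms $\fe$.

The bundle $\cT_A^\vee\boxtimes\cT_B$ is tilting over the germ of $\cY\times_S\cY$ at $(y,y)$. Let
$$\cP_{AB}=\cT_B\otimes^L_\fe\cT_A^\vee$$
be the complex corresponding to the diagonal bimodule $\fe$. It is supported on $\cX_A\times_\cY\cX_B$.
By Morita theory it is the kernel of the equivalence which sends $\cT_A$ to $\cT_B$ compatibly with
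$\fe$, and $\cP_{AA}=\cO_\Delta$. A free resolution of the bimodule $\fe$ represents $\cP_{AB}$ by sums of
copies of $\cT_A^\vee\boxtimes\cT_B$. Convolution with $\cP_{BB'}$ replaces $\cT_B$ by $\cT_{B'}$ in this complex, and so
yields $\cP_{AB'}$. Over $S^\circ$ the evaluation map identifies $\cP_{AB}$ with the structure sheaf of the
graph, compatibly with convolution.

Let $P$ be the derived restriction of $\cP_{AB}$ to $X_A\times X_B$. Its derived fibre at $(x,x')$ is dual to
the groups $\Ext^i$ between the modules $(T_A^C)_x^\vee$ and $(T_B^C)_{x'}^\vee$ over the special fibre of $\fe$.
They vanish for $i<0$, and by Serre duality on $X_B$ also for $i>2n$. So $P$ is locally a complex of
vector bundles in degrees $[-2n,0]$. Its support lies in $X_A\times_YX_B$, which has codimension
$\geq2n$ by (3) of Sect.\ \ref{walls}. By the acyclicity lemma $P$ is a Cohen--Macaulay sheaf. Hence
$\cP_{AB}$ is a sheaf, flat over $S$.

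By flatness $\cP_{AB}$ embeds in the direct image of the structure sheaf of the graph over $S^\circ$.
Its image is the image of $\cT_A^\vee\boxtimes\cT_B$ under evaluation. This subsheaf depends only on the
local isomorphism class of $\cT_A$. So the germs glue near the compact special fibre. The
convolution isomorphisms glue as well, since they are prescribed over $S^\circ$.

Finally, let $C,C'$ lie on the same side of $w$. By Prop.\ \ref{exist} ii) and (\ref{add}), each of the two
corresponding bundles on $\cX_A$ is, locally over $\cY_w$, a summand of a power of the other. The
same then holds for their strict transforms. So the images of the two evaluation maps agree.\qed

\begin{theorem}\label{braid}---
Let $X\to Y$ be a contraction of a compact hyperk\"ahler manifold. Then the sheaves
$\cP_{AB}:=\cP^B_{AB}$, for $A,B\in\Sigma$, define equivalences $D^b(\cX_{A,t})\cong D^b(\cX_{B,t})$ for all
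$t\in\Def(X)$. If no wall separates $B$ from both $A$ and $C$, then
$$\cP_{BC}\circ\cP_{AB}\cong\cP_{AC}.$$
Hence the fundamental groupoid of the complement of the complexified walls in $N_\IC$ acts,
up to isomorphism of functors, on the categories $D^b(X_A)$.
\end{theorem}

\prf The kernel $\cP^B_{BA}$ is inverse to $\cP^B_{AB}$, and convolution commutes with restriction
to a fibre. Take a shortest chain of adjacent chambers from $A$ to $B$. Each wall that it crosses
has $B$ and $C$ on the same side. So $\cP^B_{AB}\cong\cP^C_{AB}$ by Prop.\ \ref{kernel}, and the relation
follows. The groupoid is generated by the arrows between adjacent chambers, subject to the
equality of any two shortest chains with the same ends \cite{Sa}.\qed

We can now prove the main result.

\begin{theorem}\label{limit}---
Let $\cX\to\ID$ and $\cX'\to\ID$ be smooth proper families of compact hyperk\"ahler manifolds over
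a disk, and let $f$ be an isomorphism between them over $\ID\setminus\{0\}$. After shrinking $\ID$, there
is a perfect complex $\cP$ on $\cX\times_\ID\cX'$ such that

i) over $\ID\setminus\{0\}$ it is the structure sheaf of the graph of $f$;

ii) its derived restriction $\cP_0$ is the kernel of an equivalence $D^b(\cX_0)\cong D^b(\cX'_0)$.

\noindent
The Mukai vector of $\cP_0$ is the limit of the classes of the graphs. So the equivalence acts on
cohomology by parallel transport, and in particular as an isomorphism of graded rings.
\end{theorem}

\prf Identify the cohomology of the two families by means of $f$. This respects the Hodge
structures and the positive cones of the special fibres. Join general K\"ahler classes $\omega$ of
$\cX_0$ and $\omega'$ of $\cX_0'$ by a segment. It crosses finitely many walls $z_1^\perp,\dots,z_b^\perp$, one at a time.

No $z_i$ is of type $(1,1)$ on all of $\ID$. For small $t\ne0$ the $(1,1)$-parts of $\omega$ and $\omega'$ are
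K\"ahler classes on $\cX_t\cong\cX_t'$, and they cannot lie on opposite sides of a wall. After shrinking
$\ID$, each $z_i$ is therefore of type $(1,1)$ only at the origin.

At each crossing in turn, apply Thm.\ \ref{braid} to the contraction of a very general class of the
facet. Pull the models and the kernels back to $\ID$. For the $i$-th contraction $N=\IQ z_i$, so the
punctured disk maps to $S^\circ$. By convolution we obtain a family $\cX''\to\ID$ and an invertible
kernel on $\cX\times_\ID\cX''$. Over $\ID\setminus\{0\}$ this kernel is the structure sheaf of the graph of an
isomorphism $g$.

The class $\omega'$ is K\"ahler on $\cX''_0$. By the Torelli theorem \cite[Thm.\ 1.3]{M1}, the
identification of $H^2(\cX_0'')$ with $H^2(\cX_0')$ comes from an isomorphism. By the local Torelli
theorem this extends to an isomorphism $\psi:\cX''\cong\cX'$. Then $f$ and $\psi g$ differ by an
automorphism over $\ID\setminus\{0\}$ which acts trivially on $H^2$. Such automorphisms form a local
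system on $\ID$ \cite[Thm.\ 2.1]{HT2}. So we can change $\psi$ to achieve $f=\psi g$. This proves i) and ii).

The Mukai vector of $\cP_t$ is a flat section, and for $t\ne0$ it is the class of the graph.\qed

\begin{corollary}\label{transport}---
Let $X$ and $X'$ be compact hyperk\"ahler manifolds, and let $\gamma:H^2(X,\IZ)\to H^2(X',\IZ)$ be a
parallel transport operator respecting the Hodge structures. Then there is a Fourier--Mukai
equivalence $D^b(X)\cong D^b(X')$ which acts on cohomology as a graded ring isomorphism extending
$\gamma$. In particular, birational compact hyperk\"ahler manifolds are derived equivalent, by a kernel
whose Mukai vector is the class of the limit cycle $\Gamma$ of \cite[Thm.\ 2.5]{H}.
\end{corollary}

\prf Cross the walls between $\cK_X$ and $\gamma^{-1}\cK_{X'}$ by Prop.\ \ref{models}, and restrict to a general
disk in $\Def(X)$. By the Torelli theorem the last special fibre is $X'$, marked by $\gamma$. Now apply
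Thm.\ \ref{limit}. For the second assertion apply it to the families of \cite[Thm.\ 2.5]{H}.\qed

If the Picard lattice of $X$ is negative definite, all walls pass through a common class of
$\cC_X$. Thm.\ \ref{braid} then covers all chambers at once. In general our kernels depend on a
prime which is chosen for the given contraction, and we leave open the following

\bigskip\noindent
{\bf Question} --- {\it Can the kernels $\cP_{AB}$ be chosen for all chambers of $\cC_X$
simultaneously, so that the relations of Thm.\ \ref{braid} hold?}

\end{document}
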